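\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation and Remarks}
\newcommand\reg{\operatorname{reg}}
\newcommand\Sing{\operatorname{Sing}}
\newcommand\PP{\mathbb{P}}
\newcommand\CC{\mathbb{C}}
\newcommand\cO{\mathcal{O}}
\newcommand\cA{\mathcal{A}}
\newcommand\cC{\mathcal{C}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cH{\mathcal{H}}
\newcommand\cI{\mathcal{I}}
\newcommand\cK{\mathcal{K}}
\newcommand\cL{\mathcal{L}}
\newcommand\cN{\mathcal{N}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cT{\mathcal{T}}
\newcommand\mm{\mathfrak{m}}
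\newcommand\ff{\mathfrak{f}}
\newcommand\ext{{\textstyle\bigwedge}}

\begin{document}

\title{A CORRECTED EISENBUD--GOTO BOUND FOR ALL PROJECTIVE SURFACES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset\PP^r$ be a nondegenerate integral complex surface of degree $d$ and codimension $c\ge2$, with arbitrary singularities. We prove that
$$\reg(X)\le d-c+1+\beta(d-2)+\tbinom{\nu+1}{2},$$
where $\beta$ and $\nu$ are explicit local invariants of the singular points of a general hyperplane section. So the Eisenbud--Goto inequality, which is false for singular surfaces, holds up to a factor that depends only on the transversal singularities. The coefficient $1+\beta$ is optimal for infinitely many types of singularities. In particular, the Eisenbud--Goto inequality already fails for surfaces whose general hyperplane section has a single ordinary cusp, and the optimal coefficient for nodes and cusps is $5/4$.
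\end{abstract}

\maketitle

\section{Introduction}

\noindent Let $X\subset\PP^r$ be a nondegenerate integral complex projective variety of degree $d$ and codimension $c\ge2$. A coherent sheaf $\cF$ on a projective space is \textit{$m$-regular} if $H^i(\cF(m-i))=0$ for every $i\ge1$. The \textit{Castelnuovo--Mumford regularity} $\reg(X)$ is the smallest $m$ for which $\cI_X$ has this property. It bounds the degrees of the minimal generators of the ideal $I_X$. Eisenbud and Goto \cite{EG} conjectured that
\begin{equation}\label{EG}
\reg(X)\le d-c+1 .
\end{equation}

This inequality holds for all integral curves by Gruson--Lazarsfeld--Peskine \cite{GLP}, and for smooth surfaces by Pinkham \cite{Pi} and Lazarsfeld \cite{L}. Niu \cite{N} extended it to normal surfaces with rational, Gorenstein elliptic and log canonical singularities. Brodmann, Lee, Park and Schenzel \cite{BLPS} asked whether it holds for singular varieties with a proper $(d-c+1)$-secant line, and proved it for surfaces of maximal sectional regularity \cite{BLPS2}. In general \eqref{EG} is false, as McCullough and Peeva \cite{MP} discovered. Han and Kwak \cite{HK} then found counterexamples among non-normal surfaces in $\PP^4$. For an arbitrary surface, Kwak \cite{K} has given a bound that is quadratic in $d$.

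Two questions remain in dimension two. What should replace \eqref{EG}, and how singular must a surface be in order to violate it? We answer both in terms of a general hyperplane section $\cC$ of $X$. If the branches of $\cC$ at a singular point $p$ have multiplicities $\mu_i$ and conductor exponents $f_i$, put
\begin{equation}\label{beta}
\tau_p=\max_i\frac{f_i-1}{\mu_i},\qquad
\beta_p=\frac{\tau_p}{2}\Big(\tau_p+\frac1{\min_i\mu_i}\Big).
\end{equation}
Let $\beta$ be the largest of the numbers $\beta_p$. In Theorem \ref{main} we show that every surface satisfies
\begin{equation}\label{bound}
\reg(X)\le d-c+1+\beta(d-2)+\binom{\nu+1}{2}.
\end{equation}
Here $\nu$ is a second local invariant. It is smaller than the maximal multiplicity of a point of $\cC$, and it vanishes for planar singularities. Neither the number nor the degrees of the singular curves enter the bound, and $X$ may be arbitrarily singular at finitely many points. When $\cC$ is seminormal, both correction terms vanish. When all $\delta$-invariants of $\cC$ are at most $\delta$, the two terms add up to at most $\delta(2\delta-1)d$ (Corollary \ref{cor}).

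The correction cannot be avoided. For an ordinary cusp we have $\beta=1/4$. In Theorem \ref{sharp} we construct, for each $e\ge2$, a rational surface $X\subset\PP^4$ whose only singular curve is a line of ordinary cusps, with
$$d=4e+5\qquad\text{and}\qquad 5e+3\le\reg(X)\le5e+4 .$$
Thus the simplest curve singularity which is not seminormal already destroys \eqref{EG}, and \eqref{bound} is correct up to $1$ for these surfaces. More generally, the coefficient $1+\beta$ is optimal for the monomial singularities $\CC[[s^\mu,\ldots,s^{2\mu-1}]]$, $\mu\ge2$, and for five general smooth branches in $3$-space (Theorem \ref{sharp} and Proposition \ref{five}).

The proof of \eqref{bound} starts from Lazarsfeld's projection method \cite{L}, with additional generators as in \cite{K}. That method rests on Kodaira vanishing, which fails for non-normal surfaces. Our main new ingredient is Proposition \ref{slope}, which measures this failure by intersection theory on a family of hyperplane sections. To dispose of the finitely many special fibres of the projection, we differentiate the equations of $X$ with respect to the centre.

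\begin{remark}
Our results are confined to surfaces in characteristic zero. They do not settle \eqref{EG} for smooth varieties of higher dimension. We also do not claim that the coefficient $1+\beta$ is optimal for every type of singularity.
\end{remark}

\section{Hyperplane sections and general projections}

\noindent This section introduces the two local invariants and records two properties of a general projection to $\PP^3$. From now on $X\subset\PP^r$ is a nondegenerate integral surface over $\CC$, of degree $d$ and codimension $c=r-2\ge2$.

\begin{notation}\label{not1}
Let $\cC$ be a general hyperplane section of $X$. Let $p$ be a singular point of $\cC$, with local ring $(\cO,\mm)$ and normalization $\overline{\cO}$. Let $v_i$ be the valuations of the branches.
\begin{itemize}
\item[(A)] We put $\mu_i=v_i(\mm)$ and $f_i=v_i(\cO:\overline{\cO})$, and define $\tau_p$ and $\beta_p$ by \eqref{beta}. For general linear forms $u,v$ vanishing at $p$ we put
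$$\nu_p=\operatorname{length}\,\big(\mm^2+(u,v)\big)/(u,v).$$
Finally $\beta=\max_p\beta_p$ and $\nu=\max_p\nu_p$. Both are $0$ if $\cC$ is smooth.
\item[(B)] We have $\nu_p=0$ if $p$ is planar or if $\mm^2=u\mm$. The point $p$ is seminormal if and only if all $f_i$ equal $1$, and then $\beta_p=\nu_p=0$. For $\CC[[s^\mu,\ldots,s^{2\mu-1}]]$ we get $\beta_p=(\mu-1)/(2\mu)$ and $\nu_p=0$.
\item[(C)] Let $\delta_p=\operatorname{length}(\overline{\cO}/\cO)$. The standard inequalities $\sum f_i\le2\delta_p$ and $\operatorname{length}\cO/(u)=\sum\mu_i\le\delta_p+1$ give $\beta_p\le\delta_p(2\delta_p-1)$ and $\nu_p\le\delta_p$.
\end{itemize}
\end{notation}

\begin{notation}\label{not2}
Fix a very general subspace $\Lambda=\PP^{r-4}\subset\PP^r$. Choose coordinates $x_0,\ldots,x_3,y_1,\ldots,y_{c-1}$ such that $\Lambda=\{x=0\}$.
\begin{itemize}
\item[(A)] The projection $\pi:X\to\PP^3$ from $\Lambda$ is finite and birational onto its image. We write $\cA=\pi_*\cO_X$.
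\item[(B)] Let $\cN_j\subset\cA$ be the $\cO_{\PP^3}$-submodule generated by the monomials in $y$ of degree at most $j$, and put $\cG_j=\cN_j/\cN_{j-1}$. Then $\cN_j=\cA$ for $j\gg0$.
\item[(C)] Let $P_j$ be the $\CC[x]$-module of polynomials that are homogeneous of degree $j$ in $y$. Let $J_j\subset P_j$ consist of the $P_j$-components of those $g\in I_X$ for which $\deg_yg\le j$. Then $\cG_j$ is the sheaf associated with $P_j/J_j$. For $c=2$ the $J_j$ are Green's partial elimination ideals \cite{G}.
\end{itemize}
\end{notation}

\begin{lemma}\label{fibres}
Outside a finite subset of $\PP^3$, every nonempty fibre of $\pi$ is of one of the following types.
\begin{itemize}
\item[(a)] It lies in the smooth locus of $X$ and has length at most $2$.
\item[(b)] It is supported at a single singular point of $X$, and the square of its maximal ideal has length at most $\nu$.
\end{itemize}
\end{lemma}

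\begin{proof}
Let $p$ be a general point of a curve in $\Sing(X)$. Then $\langle\Lambda,p\rangle$ is a general subspace of codimension $3$ through $p$. It meets $X$ only at $p$, because the join of $p$ and $X$ has dimension at most $3$. So the fibre is the scheme $\operatorname{Spec}\cO/(u,v)$ of \ref{not1}(A), and it is of type (b).

A general plane in $\PP^3$ meets every curve in $\PP^3$. Over such a plane, $\pi$ is a general projection of $\cC$ to $\PP^2$. By the trisecant lemma and the usual dimension count, this projection has no fibre of length at least $3$ in the smooth locus of $\cC$. Hence $\pi$ has only finitely many such fibres.
\end{proof}

The next lemma is a variant of the Borel-fixedness of generic initial ideals, due to Galligo and Bayer--Stillman (see \cite{G}).

\begin{lemma}\label{derivative}
We have $y_a\,\dfrac{\partial}{\partial x_i}(J_{j})\subset J_{j+1}$ for all $a$, $i$ and $j$.
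\end{lemma}

\begin{proof}
For a $4\times(c-1)$ matrix $t=(t_{ia})$, consider the space of forms $g$ of degree $N$ with $\deg_yg\le j$ and $g(x-ty,y)\in I_X$. Its dimension depends only on the subspace $\{x=ty\}$, and does so semicontinuously. As $\Lambda$ is very general, this dimension is constant near $t=0$ for all $N$ and $j$. So any form $g\in I_X$ with $\deg_yg\le j$ is the member at $t=0$ of a family $g_t$ of such forms. Differentiating $g_t(x-ty,y)\in I_X$ at $t=0$ gives
$$\frac{\partial g_t}{\partial t_{ia}}\Big|_{t=0}-y_a\frac{\partial g}{\partial x_i}\in I_X .$$
The first term has degree at most $j$ in $y$, and the claim follows.
\end{proof}

\section{The normalization along a singular curve}

\noindent The aim of this section is to bound the negativity of the dualizing sheaf $\omega_X$ along the singular curves of $X$.

\begin{notation}\label{not3}
Let $\overline X\to X$ be the normalization and $\widetilde X\to\overline X$ a resolution.
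\begin{itemize}
\item[(A)] Let $\omega_0\subset\omega_X$ be the direct image of $\omega_{\widetilde X}$. The vanishing theorems of Grauert--Riemenschneider and Kawamata--Viehweg \cite[Section 4.3]{PAG} give $h^2(\omega_0)=1$ and $H^1(\omega_0(1))=0$. We put
$$\cT=\pi_*(\omega_X/\omega_0)(2).$$
This sheaf is supported on $\pi(\Sing(X))$, which has dimension at most $1$.
\item[(B)] We may assume that $x_0,x_1$ span a general pencil of hyperplanes. Its base locus on $X$ consists of $d$ smooth points. So it defines a finite map $q:\Sing(X)\to\PP^1$, and likewise on every thickening of $\Sing(X)$ or of $\pi(\Sing(X))$. The geometric generic member of the pencil is an integral curve with the same invariants $\mu_i,f_i$ as $\cC$.
\item[(C)] Let $Q$ be the quotient of $\cO_{\overline X}/\cO_X$ by its largest subsheaf of finite length. Then $\cQ=q_*Q$ is a vector bundle on $\PP^1$. Its geometric generic fibre is $\bigoplus_pQ_p$. Here $p$ runs through the singular points of the geometric generic member, and $Q_p$ is the module $\overline{\cO}/\cO$ at $p$.
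\item[(D)] On a normal projective surface $Y$ we use Mumford's intersection product of Weil divisors \cite{M}. Effective divisors without a common component have nonnegative product. If $\sigma\subset Y$ is a smooth curve and $Z$ is a Weil divisor, then $\cO_Y(-Z)/\cO_Y(-Z-\sigma)$ is a line bundle on $\sigma$, and
\begin{equation}\label{mumford}
\deg\big(\cO_Y(-Z)/\cO_Y(-Z-\sigma)\big)\le-Z\cdot\sigma .
\end{equation}
Indeed, let $\epsilon$ be a resolution of $Y$ and $\sigma'$ the strict transform of $\sigma$. Then $\cO_Y(-Z)=\epsilon_*\cO(\lfloor-\epsilon^*Z\rfloor)$. So the quotient embeds in a line bundle of degree $\lfloor-\epsilon^*Z\rfloor\cdot\sigma'\le-\epsilon^*Z\cdot\sigma'$.
\end{itemize}
\end{notation}

\begin{proposition}\label{slope}
Let $j\ge1$ and $\psi\in H^0(\PP^1,(\ext^j\cQ)(-m))$. Suppose that for some $p$ the component $\psi_p$ of $\psi$ in $\ext^jQ_p$ is nonzero. Then $m\le\beta_p(d-2)$.
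\end{proposition}

\begin{proof}
\textit{Step 1: a nef divisor.} Choose a finite cover $B\to\PP^1$, with $B$ smooth and connected, such that $p$ and all its branches are rational over $\CC(B)$. Let $n$ be its degree, and let $\cO_B(1)$ be the pull-back of $\cO_{\PP^1}(1)$. Let $X_1\subset X\times\PP^1$ be the blow-up of the base points of the pencil, and let $Y$ be the normalization of $X_1\times_{\PP^1}B$. It comes with maps $g:Y\to X$ and $\varphi:Y\to B$ such that $(g,\varphi)$ is finite. The point $p$ gives a map $\gamma:B\to\Sing(X)$, and its branches give sections $\sigma_i\subset Y$ of $\varphi$. The pull-back $H$ of the hyperplane class satisfies $H^2=nd$ and $H\cdot\sigma_i=n$. Put
$$D=\sum_i\mu_i\sigma_i,\qquad L=H-D .$$

Complete $x_0,x_1$ to a system of coordinates by linear forms $w_a$. Let $\xi$ be the section of $\cO_Y(H)\otimes\varphi^*\cO_B(-1)$ that is the common factor of $g^*x_0$ and $g^*x_1$. It vanishes only over the base points. Consider the sections
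$$z_a=g^*w_a-\xi\cdot\varphi^*\gamma^*w_a\in H^0(Y,\cO_Y(H)).$$
They vanish simultaneously exactly where $g=\gamma\circ\varphi$. This locus is finite over $B$, so it consists of the $\sigma_i$ and finitely many points. On the generic member of the pencil the $z_a/\xi$ generate the maximal ideal of $p$. Hence the fixed divisor of the linear system spanned by the $z_a$ is exactly $D$. It follows that $L\cdot\sigma_i\ge0$ and $L^2\ge0$. As $\sum\mu_i\ge2$, we obtain
\begin{equation}\label{nef}
\sum_i\mu_i\,(L\cdot\sigma_i)=L\cdot H-L^2\le n(d-2).
\end{equation}

\textit{Step 2: a filtered bundle.} Consider the pairs $\alpha=(i,a)$ where $a$ is an integer with $0\le a\le\tau_p\mu_i$. Give $\alpha$ the weight $\lambda_\alpha=a/\mu_i$, and write $\sigma_\alpha=\sigma_i$. Order the pairs totally, by nondecreasing weight. Put
$$Z_\alpha=\sum_{\alpha'<\alpha}\sigma_{\alpha'},\qquad Z=\sum_\alpha\sigma_\alpha,\qquad \cE=\varphi_*\big(\cO_Y/\cO_Y(-Z)\big).$$
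Then $\cE$ is a vector bundle on $B$, with a decreasing filtration whose quotients are the line bundles $\cL_\alpha=\cO_Y(-Z_\alpha)/\cO_Y(-Z_\alpha-\sigma_\alpha)$. The $\mathbb{Q}$-divisor $Z_\alpha-\lambda_\alpha D$ is effective and does not contain $\sigma_\alpha$. So \eqref{mumford} gives
\begin{equation}\label{pieces}
\deg\cL_\alpha\le-\lambda_\alpha\,D\cdot\sigma_\alpha=\lambda_\alpha\,(L\cdot\sigma_\alpha-n).
\end{equation}

\textit{Step 3: a section of an exterior power.} The coefficient of $\sigma_i$ in $Z$ is at least $f_i$. Therefore $Q_p$ is the quotient of the generic fibre of $\cE$ by the image of the local ring at $p$. Choose monomials $M_1,\ldots,M_t$ in the $z_a/\xi$ that form a basis of this image, and let $k_l=\deg M_l$. Then $M_l$ is a global section of $\cE(k_l)$. It vanishes to order at least $k_l\mu_i$ along $\sigma_i$, so it lies in the part of weight at least $k_l$.

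Local sections of $\cQ$ lift to regular functions on $\overline X$, and these pull back to $Y$. So $\psi_p$ lifts, locally on $B$, to a regular section of $(\ext^j\cE)(-m)$. The product of such a lift with $M_1\wedge\cdots\wedge M_t$ does not depend on the lift. With $k=\sum k_l$ we thus get a nonzero global section
$$M_1\wedge\cdots\wedge M_t\wedge\psi_p\in H^0\big(B,(\ext^{t+j}\cE)(k-m)\big),$$
which lies in the part of total weight at least $k$. This part is filtered by the line bundles $\bigotimes_{\alpha\in I}\cL_\alpha$ with $|I|=t+j$ and $\sum_{\alpha\in I}\lambda_\alpha\ge k$. For at least one such $I$ we must have $n(m-k)\le\sum_{\alpha\in I}\deg\cL_\alpha$. By \eqref{pieces},
$$nm\le\sum_{\alpha\in I}\lambda_\alpha(L\cdot\sigma_\alpha)
\le\sum_i(L\cdot\sigma_i)\sum_{0\le a\le\tau_p\mu_i}\frac a{\mu_i}
\le\beta_p\sum_i\mu_i(L\cdot\sigma_i).$$
Now \eqref{nef} completes the proof.
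\end{proof}

\begin{corollary}\label{torsion}
Put $\theta=\lfloor\beta(d-2)\rfloor$. For every $j\ge1$, the exterior power $\ext^j\cT$ over $\cO_{\PP^3}$ is $\theta$-regular.
\end{corollary}

\begin{proof}
Only the vanishing of $H^1((\ext^j\cT)(\theta-1))$ is in question. The surface $\overline X$ is Cohen--Macaulay and has isolated singularities. So duality gives a surjection
$$\cT\longrightarrow\mathcal{E}xt^2(\pi_*Q,\omega_{\PP^3})(2)$$
whose kernel has finite length. We may replace $\cT$ by this quotient. Then duality for $q$ gives $q_*\cT=\cQ^\vee$.

Suppose that the group is nonzero. Serre duality on $\PP^1$ yields a nonzero map $q_*\ext^j\cT\to\cO_{\PP^1}(-\theta-1)$. Composing it with the surjection $\ext^j\cQ^\vee\to q_*\ext^j\cT$, we get a nonzero section $\psi$ of $(\ext^j\cQ)(-\theta-1)$. By Lemma \ref{fibres}, different points $p$ have different images in $\PP^3$. So the surjection kills all products that involve two different points, and $\psi$ lies in $\bigoplus_p\ext^jQ_p$. Hence some $\psi_p$ is nonzero. Proposition \ref{slope} gives $\theta+1\le\beta(d-2)$, a contradiction.
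\end{proof}

\section{The regularity of an arbitrary surface}

\noindent In this section we prove the main result.

\begin{theorem}\label{main}
Let $X\subset\PP^r$ be a nondegenerate integral complex surface of degree $d$ and codimension $c\ge2$. Let $\beta$ and $\nu$ be as in \ref{not1}. Then
$$\reg(X)\le d-c+1+\lfloor\beta(d-2)\rfloor+\binom{\nu+1}{2}.$$
\end{theorem}

The proof needs a construction and two lemmas.

\begin{notation}\label{not4}
We keep the notation $\theta=\lfloor\beta(d-2)\rfloor$, and put $m_0=d-c+1+\binom\nu2$.
\begin{itemize}
\item[(A)] Choose general forms $g_2,\ldots,g_{\nu+1}$ on $\PP^r$ with $\deg g_s=s$. Together with $1,y_1,\ldots,y_{c-1}$ they define a map
$$\cF=\cO_{\PP^3}\oplus\cO_{\PP^3}(-1)^{c-1}\oplus\bigoplus_{s=2}^{\nu+1}\cO_{\PP^3}(-s)\longrightarrow\cA .$$
Let $\cK$ be its kernel and $\cN\subset\cN_{\nu+1}$ its image.
\item[(B)] The sheaf $\cA/\cN$ has finite length. To see this, use Lemma \ref{fibres}. On a fibre of type (a), the elements $1,y_1,\ldots,y_{c-1}$ span all functions. On a fibre of type (b), they span a subspace of codimension at most $\nu$. The Hilbert function of a finite scheme increases strictly until it reaches the length. So each successive $g_s$ enlarges the span, as long as the span is proper. It suffices to arrange this at one general point of each singular curve.
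\item[(C)] The sheaf $\cK$ is reflexive of rank $\rho=c+\nu$, so it is locally free outside a finite set. We have $H^0(\cK(1))=0$ because $X$ is nondegenerate. The sheaf $\cH=\cK^\vee(-2)$ has $c_1(\cH)=m_0-2$. So there are natural maps
\begin{equation}\label{maps}
\ext^{\rho-1}\cH\longrightarrow\cK(m_0),\qquad \ext^\rho\cH\longrightarrow\cO_{\PP^3}(m_0-2),
\end{equation}
which are isomorphisms outside a finite set. We write the image of the second one as $\ff(m_0-2)$, where $\ff$ is an ideal sheaf of finite colength.
\end{itemize}
\end{notation}

\begin{lemma}\label{regK}
The sheaf $\cK$ is $(m_0+\theta)$-regular, and $\ff$ is $(m_0+\theta-2)$-regular.
\end{lemma}

\begin{proof}
In view of \eqref{maps}, it is enough to show that every $\ext^j\cH$ is $\theta$-regular.

As $\cA/\cN$ has finite length, $\mathcal{E}xt^1(\cN,\cO_{\PP^3})=\mathcal{E}xt^1(\cA,\cO_{\PP^3})=\pi_*\omega_X(4)$. Dualizing $0\to\cK\to\cF\to\cN\to0$ therefore exhibits $\cH$ as an extension of $\pi_*\omega_X(2)$ by $\cF^\vee(-2)$. Let $\cH_0\subset\cH$ be the preimage of $\pi_*\omega_0(2)$. We have exact sequences
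$$0\to\cF^\vee(-2)\to\cH_0\to\pi_*\omega_0(2)\to0,\qquad 0\to\cH_0\to\cH\to\cT\to0 .$$

We first check that $\cH_0$ is $0$-regular. The vanishing of $H^1(\omega_0(1))$ gives $H^1(\cH_0(-1))=0$. Since $\cT$ is supported in codimension at least $2$, we have $\cH_0^\vee=\cK(2)$. So $H^3(\cH_0(-t))$ is dual to $H^0(\cK(t-2))$, which vanishes for $t\le3$. Finally there is an exact sequence
$$0\to H^2(\cH_0(-2))\to H^2(\omega_0)\to H^3(\cF^\vee(-4))\to H^3(\cH_0(-2))=0 .$$
Both $H^2(\omega_0)$ and $H^3(\cF^\vee(-4))$ are one-dimensional, so $H^2(\cH_0(-2))=0$.

Next, tensoring with $\cH_0$ preserves $0$-regularity (compare \cite[Section 1.8]{PAG}). Indeed, a $0$-regular sheaf has a resolution whose $i$-th term is a sum of copies of $\cO_{\PP^3}(-i)$. After tensoring with $\cH_0$, its higher homology is supported in dimension at most $1$, because $\cH_0$ is locally free outside such a set. Homology of this dimension does not affect the usual chase of cohomology. Hence all tensor powers of $\cH_0$ are $0$-regular. In characteristic zero, so are their direct summands $\ext^j\cH_0$.

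Now $\ext^j\cH$ has a filtration whose $i$-th piece is a quotient of $\ext^{j-i}\cH_0\otimes\ext^i\cT$. For $i=0$ it is a quotient of $\ext^j\cH_0$ by a subsheaf of dimension at most $1$, so it is $0$-regular. For $i\ge1$ it is a quotient of a sum of copies of $\ext^i\cT$, because $\cH_0$ is globally generated. In dimension at most $1$ regularity passes to quotients. So this piece is $\theta$-regular by Corollary \ref{torsion}.
\end{proof}

\begin{lemma}\label{kill}
The ideal $\ff$ annihilates $\cA/\cN$.
\end{lemma}

\begin{proof}
Let $z\in\PP^3$ be a closed point. As $\cA$ has no nonzero subsheaf of finite length, local cohomology gives
$$(\cA/\cN)_z\subset H^1_z(\cN)\cong H^2_z(\cK).$$
The ideal $\ff_z$ is generated by elements $h_1\wedge\cdots\wedge h_\rho$ with $h_i\in\cK_z^\vee$. By Cramer's rule and reflexivity, multiplication by such an element on $\cK_z$ factors through $(h_1,\ldots,h_\rho):\cK_z\to\cO_{\PP^3,z}^{\,\rho}$. Since $H^2_z(\cO_{\PP^3})=0$, it annihilates $H^2_z(\cK)$.
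\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $k=m_0+\theta+\nu-1$. We must show that $\cI_X$ is $(k+1)$-regular. By Lemma \ref{regK}, the sheaf $\cK$ is $(k+1)$-regular. This gives $H^i(\cN(k-i))=0$ for $i=1,2$, and hence $H^i(\cO_X(k-i))=0$ for $i=1,2$. It remains to show that every section of $\cA(k)$ comes from a form of degree $k$.

Call a section of $\cN_j(k)$, or of a quotient of it, \textit{polynomial} if it comes from a form of degree $k$ whose degree in $y$ is at most $j$. All sections of $\cN(k)$ come from forms, because $H^1(\cK(k))=0$. By Lemma \ref{kill}, the sheaf $\cN_{\nu+2}/\cN$ is a quotient of a sum of sheaves $(\cO_{\PP^3}/\ff)(-j)$ with $j\le\nu+2$. For these $j$ we have $k-j\ge m_0+\theta-3$, so $H^1(\ff(k-j))=0$ by Lemma \ref{regK}. Hence all sections of $(\cN_{\nu+2}/\cN)(k)$ are polynomial.

It now suffices to prove that all sections of $\cG_j(k)$ are polynomial for $j\ge\nu+2$. These sheaves have finite length, and the case $j=\nu+2$ has just been settled. Let $\nu+2<j\le k+1$, and assume the claim for $j-1$. By Lemma \ref{derivative}, the operators $y_a\partial/\partial x_i$ induce $\CC$-linear maps of sheaves $\cG_{j-1}(k)\to\cG_j(k)$. They take polynomial sections to polynomial sections. A section $s$ of $\cG_{j-1}(k-1)$ is locally represented by rational expressions of degree $k-j$ in $x$. So Euler's formula gives
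$$\sum_{i=0}^3y_a\frac{\partial}{\partial x_i}(x_is)=(k-j+4)\,y_as .$$
The sections $x_is$ are polynomial by induction, and $k-j+4\ne0$. Thus $y_as$ is polynomial. As $\cG_{j-1}$ has finite length, the sections $y_as$ span $H^0(\cG_j(k))$. This proves the claim for $j\le k+1$.

Finally, $k+1\ge\nu+2$, and the only polynomial section of $\cG_{k+1}(k)$ is zero. So $\cG_{k+1}=0$, and therefore $\cG_j=0$ for all $j>k$.
\end{proof}

\begin{corollary}\label{cor}
Let $X$ be as in Theorem \ref{main}, and let $\cC$ be a general hyperplane section.
\begin{itemize}
\item[(a)] If every point of $\cC$ has $\delta$-invariant at most $\delta$, then
$$\reg(X)\le d-c+1+\delta(2\delta-1)d .$$
\item[(b)] If $\cC$ has only nodes and ordinary cusps, then $\reg(X)\le d-c+1+(d-2)/4$.
\item[(c)] If $\cC$ is seminormal, then $\reg(X)\le d-c+1$. Equality holds if in addition $X$ has a proper $(d-c+1)$-secant line.
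\end{itemize}
\end{corollary}

\begin{proof}
Combine Theorem \ref{main} with \ref{not1}(B) and (C). For (a), note that $\binom{\delta+1}2\le2\delta(2\delta-1)$. For the last assertion, a proper $m$-secant line forces $\reg(X)\ge m$.
\end{proof}

\section{Surfaces of large regularity}

\noindent We now show that the coefficient of $d$ in Theorem \ref{main} cannot be lowered in general. Below, $\mathbb{L}$ denotes the line $\{y=0\}$ in a projective space with coordinates $x_0,x_1,y_0,\ldots,y_\mu$.

\begin{theorem}\label{sharp}
Let $\mu\ge2$ and $e\ge2$. There is a nondegenerate rational surface $X\subset\PP^{\mu+2}$ containing $\mathbb{L}$, with the following properties.
\begin{itemize}
\item[(a)] Its degree is $d=4e+5$ if $\mu=2$, and $d=\mu^2e+2\mu(\mu+2)$ if $\mu\ge3$.
\item[(b)] At every point of $\mathbb{L}$, the completed local ring of $X$ is $\CC[[x,s^\mu,\ldots,s^{2\mu-1}]]$. Outside $\mathbb{L}$, the surface has only finitely many singular points.
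\item[(c)] The ideal $I_X$ has a minimal generator of degree at least $\frac{\mu(3\mu-1)}2e+\mu+1$.
\end{itemize}
Thus $\beta=(\mu-1)/(2\mu)$ and $\nu=0$, and $\reg(X)/d$ tends to $1+\beta$ as $e\to\infty$. For $\mu=2$ we have $5e+3\le\reg(X)\le5e+4$, and $X$ violates \eqref{EG}.
\end{theorem}

\begin{proof}
\textit{Step 1: the smooth model.} We start with a smooth rational surface $S$, a divisor $h$ on $S$, and a smooth ample rational curve $A\subset S$ with $h\cdot A=\mu e+1$.
\begin{itemize}
\item For $\mu=2$, let $S$ be the blow-up of $\PP^2$ at one point, with exceptional curve $E_0$ and ruling $F$. Let $h$ be the pull-back of a line, and let $A\in|h+2eF|$ be general.
\item For $\mu\ge3$, let $S=\PP^1\times\PP^1$. Let $h$ be of type $(\mu+1,\mu)$, and let $A$ be of type $(e-1,1)$.
\end{itemize}
Blow up $A^2+e$ distinct points $p_i\in A$, none of them on $E_0$. Call the result $\widetilde X$. The strict transform $\ell$ of $A$ satisfies $\ell^2=-e$. Let $s$ be the section of $\cO(\ell)$ that defines it, and put $H=\mu\ell+h$. Then $H\cdot\ell=1$, and $H^2=\mu^2e+2\mu+h^2$ is the number in (a). The morphism given by $|h|$ contracts disjoint $(-1)$-curves, namely the exceptional curves over the $p_i$ and, for $\mu=2$, the curve $E_0$. Elsewhere it is an embedding. All contracted curves meet $\ell$, and they do so transversally.

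\textit{Step 2: the linear system.} We have $H^1(\cO(h))=0$ and $(h+i\ell)\cdot\ell>0$ for $i\le\mu$. So $H^1(\cO(h+i\ell))=0$ for $0\le i\le\mu$. Consequently all sections of $\cO_\ell(H)$ and of $\cO_\ell(H-\ell)$ extend to $\widetilde X$. These bundles have degrees $1$ and $e+1$. Let $x_0,x_1$ be general sections of $\cO(H)$. Then $x=(x_0:x_1)$ is a morphism near $\ell$, and it maps $\ell$ isomorphically onto $\PP^1$. Adding elements of $s\cdot H^0(\cO(H-\ell))$ to $x_0,x_1$ changes the normal derivative of $x$ at a given point of $\ell$ arbitrarily. So at the points of $\ell$, the fibres of $x$ are transversal to the contracted curves.

It follows that $|h|$ embeds every fibre of the finite flat map $x:\mu\ell\to\PP^1$. These fibres have length $\mu$. On $\PP^2$ (for $\mu=2$) or $\PP^1\times\PP^1$ (for $\mu\ge3$), the system $|h|$ separates all subschemes of this length. So $H^0(\cO(h))$ generates the vector bundle $\mathcal V=x_*\cO_{\mu\ell}(h)$. This bundle has rank $\mu$ and degree
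$$N=\sum_{i=0}^{\mu-1}(h-i\ell)\cdot\ell=\frac{\mu(3\mu-1)}2\,e+\mu .$$
As $\PP^1$ is a curve, $\mu+1$ general sections $w_0,\ldots,w_\mu$ of $\cO(h)$ already generate $\mathcal V$. They give an exact sequence
\begin{equation}\label{kernel}
0\longrightarrow\cO_{\PP^1}(-N)\longrightarrow\cO_{\PP^1}^{\,\mu+1}\longrightarrow\mathcal V\longrightarrow0 .
\end{equation}
The $w_a$ have no common zero. Let $X$ be the image of the morphism
$$\phi=(x_0:x_1:s^\mu w_0:\cdots:s^\mu w_\mu):\widetilde X\longrightarrow\PP^{\mu+2}.$$
It is nondegenerate, since these sections are linearly independent.

\textit{Step 3: the singularities.} The preimage of $\mathbb{L}$ is $\ell$, which is mapped isomorphically onto $\mathbb{L}$. At a point of $\ell$ we may use $x$ and $s$ as local coordinates. By \eqref{kernel}, the functions $s^\mu w_a$ generate $(s^\mu)/(s^{2\mu})$ over $\CC[[x]]$. So the completed local ring of $X$ is $\CC[[x]]+s^\mu\CC[[x,s]]$, as claimed in (b). In particular $\phi$ is an isomorphism over $U\setminus\mathbb{L}$ for some neighbourhood $U$ of $\mathbb{L}$ in $X$. Hence $\phi$ is birational, which proves (a).

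Suppose that a curve $\Gamma\ne\ell$ in $\widetilde X$ is mapped onto a curve in $\Sing(X)$. By the previous paragraph, $\Gamma$ is disjoint from $\ell$. So it is not contracted by $|h|$. Its image in $S$ meets the ample curve $A$, and therefore passes through some $p_i$. The fibre of $(w_0:\cdots:w_\mu):S\to\PP^\mu$ through $p_i$ is a single reduced point. This is clear for $\mu=2$, and for $\mu\ge3$ it holds because the $w_a$ are general. The same is then true of the fibre of $\phi$ through a general point of $\Gamma$. So $X$ is smooth at the image of this point, a contradiction. This completes the proof of (b).

\textit{Step 4: the equations.} Let $G\in I_X$ be a form of degree $k$, and write
$$G\equiv G'(x)+\sum_aG_a(x)\,y_a\pmod{(y)^2}.$$
Restriction to $\ell$ gives $G'=0$. Dividing $\phi^*G$ by $s^\mu$, we see that $\sum G_a(x)w_a$ vanishes on $\mu\ell$. By \eqref{kernel}, the vector $(G_a)$ is then a section of $\cO_{\PP^1}(k-1-N)$. So all forms of degree at most $N$ in $I_X$ lie in $(y)^2$. But $X$ has embedding dimension $\mu+1$ along $\mathbb{L}$, so $I_X\not\subset(y)^2$. This proves (c). The last assertions follow from (a), (c), \ref{not1}(B) and Theorem \ref{main}.
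\end{proof}

The coefficient is also attained by a singularity all of whose branches are smooth.

\begin{proposition}\label{five}
For every $d\ge9$ there is a nondegenerate rational surface $X\subset\PP^4$ of degree $d$ with $\beta=1$ and $\reg(X)\ge2d-12$. Its general hyperplane section has a single singular point, with five smooth branches.
\end{proposition}

\begin{proof}
Put $e=d-5$. Let $t:\PP^1\to\PP^1$ be a map of degree $5$. Let $w:\PP^1\to\PP^2$ be given by a general $3$-dimensional subspace $W\subset H^0(\cO_{\PP^1}(e))$. For a fixed fibre of $t$, it is a condition of codimension at least $2$ on $W$ that the fibre is not embedded, or that it has a collinear subscheme of length $4$. So every fibre is embedded and imposes independent conditions on conics. This gives an exact sequence
$$0\longrightarrow\cO_{\PP^1}(4-2e)\longrightarrow\operatorname{Sym}^2W\otimes\cO_{\PP^1}\longrightarrow t_*\cO_{\PP^1}(2e)\longrightarrow0 .$$

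Let $X$ be the union of the lines that join $t(z)\in\mathbb{L}$ to the point $w(z)$ of the plane $\{x_0=x_1=0\}$, for $z\in\PP^1$. It has degree $5+e$. As $(t,w)$ is an embedding and $w$ is birational, $\mathbb{L}$ is its only singular curve. A general hyperplane section has five smooth branches at its point on $\mathbb{L}$. Their tangent directions are five points of $\PP^2$, no three of them collinear. So $\mu_i=1$ and $f_i=2$, and $\beta=1$.

The ideal $I_X$ is bihomogeneous in $x$ and $y$, and it has no nonzero element of degree at most $1$ in $y$. By the exact sequence, its first element of degree $2$ in $y$ has degree $2e-4$ in $x$. This is a minimal generator of degree $2e-2=2d-12$.
\end{proof}

\end{document}
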